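\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amssymb,mathtools,tikz-cd}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\MF}{\mathbf{M}\mathbb{F}_2}
\newcommand{\MGL}{\mathbf{MGL}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\cell}{\mathbf{cell}}
\newcommand{\mmf}{\mathbf{mmf}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mm}{/\!/}
\newcommand{\LK}{L_{K(1)}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
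\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\alph{equation}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\title{On equivariant and motivic modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a spectrum of motivic modular forms over $\Spec\Z[1/2]$, and hence over every field of characteristic not $2$. It is a cellular $E_\infty$-ring with mod $2$ motivic cohomology $\cA\mm\cA(2)$, and its complex Betti realization is $\tmf$ after $2$-completion. The construction reverses Betti realization. We show that a $C_2$-spectrum with strongly even real bordism, equipped with a suitable Adams operation, has a canonical motivic lift. We apply this to a $C_2$-equivariant $E_\infty$-refinement of $\tmf$, whose geometric fixed points are cut out of the Tate spectrum by the $K(1)$-local Tate-valued Frobenius.
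\end{abstract}

\maketitle

\section{Introduction}

The spectra $H\Z$, $ko$ and $\tmf$ are successively better approximations to the $2$-primary sphere. They are computable because their mod $2$ cohomology is $A\mm A(n)$ for $n=0,1,2$, where $A(n)$ is the subalgebra of the Steenrod algebra generated by $\Sq^1,\dots,\Sq^{2^n}$. The first two have well-known motivic counterparts, namely motivic cohomology and very effective Hermitian $K$-theory \cite{IS,ARO}. Isaksen \cite{Isa} asked for the third, a spectrum of \emph{motivic modular forms} whose cohomology is the quotient $\cA\mm\cA(2)$ of the motivic Steenrod algebra. Over $\CC$ such a spectrum was constructed by Gheorghe, Isaksen, Krause and Ricka \cite{GIKR}, and it is one of the tools behind the computation of the stable stems up to dimension $90$ \cite{IWX}. Their construction uses a description of $\CC$-motivic spectra as filtered spectra, and does not carry over to general fields.

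Over $\R$ the natural substitute is $C_2$-equivariant homotopy theory. Heard \cite{Heard} showed that Betti realization matches the slice towers of quotients of $\MGL$ with those of the corresponding quotients of the real bordism spectrum $M\R$, and deduced that the latter are even in the sense of Hill and Meier. One can ask for a converse, which would produce motivic spectra from even equivariant ones. We prove such a converse over $\Z[1/2]$, and use it to answer Isaksen's question.

\begin{thm}\label{thm:main}
There is a cellular $E_\infty$-ring $\mmf\in\SH(\Z[1/2])$, together with a map $\iota\colon\mmf\to\MF$, with the following properties.
\begin{enumerate}
\item Let $S$ be $\Spec\Z[1/2]$ or the spectrum of a field of characteristic not $2$. Then $\MF\otimes\mmf_S$ is a sum of bigraded suspensions of $\MF$, and $\iota$ induces an isomorphism
\[
\cA\mm\cA(2)\cong H^{*,*}(\mmf_S;\F_2).
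\]
\item After $2$-completion, the complex Betti realization of $\mmf$ is the $E_\infty$-ring $\tmf$, and its real Betti realization is the spectrum $\bigvee_{i\ge0}\Sigma^{8i}ko$.
\item Over $\Z[1/2]$ there is a ring isomorphism $\MGL_{2*,*}(\mmf)\cong MU_{2*}(\tmf)\otimes\Z_2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:adams}
Over every field $k$ of characteristic not $2$, the $E_2$-term of the motivic Adams spectral sequence of $\mmf_k$ is
\[
\Ext_{\cA(2)}\bigl(H^{*,*}(k;\F_2),H^{*,*}(k;\F_2)\bigr).
\]
The spectral sequence converges conditionally to the homotopy of the $(2,\eta)$-completion of $\mmf_k$.
\end{cor}

The closest earlier work is a preprint of Ricka \cite{Ricka}. It proposes to construct $\mmf$ over $\R$ by building a $C_2$-equivariant version of $\tmf$ from a splitting of its Tate spectrum, and then transporting it to motivic spectra. We take this general strategy from there. As far as we know, existence over $\R$ has continued to be regarded as open; for instance, Emming \cite{Emming} computes the $E_2$-term of Corollary~\ref{cor:adams} for $k=\R$ as that of a hypothetical spectrum. We use no result of \cite{Ricka}, and we know of no earlier construction over $\Q$ or $\Z[1/2]$.

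\subsection*{Outline of the proof}
The proof has a motivic half and an equivariant half, which are independent.

In Section~\ref{sec:real} we attach to a cellular motivic spectrum over $\Z[1/2]$ its $C_2$-equivariant Betti realization, together with the action of Frobenius at $3$ on the underlying spectrum. That the real place and the prime $3$ control $\Z[1/2]$ at the prime $2$ is an idea of B\"okstedt and Dwyer--Friedlander \cite{DF}, which was brought to motivic spectra by Bachmann and {\O}stv{\ae}r \cite{BO}. In Section~\ref{sec:lift} we go back, by applying the right adjoint of realization and taking a connective cover. Theorem~\ref{thm:lift} computes the motivic homology of the result, provided that the real bordism of the input is strongly even. The cover is a cellular version of the one for the Chow $t$-structure of Bachmann--Kong--Wang--Xu \cite{BKWX}. Related passages from topology to motivic spectra appear in \cite{GIKR,BS,BHS,BBX}.

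In Section~\ref{sec:equiv} we construct the input. We must choose its geometric fixed points inside
\[
\tmf^{tC_2}\simeq\prod_{i\in\Z}\Sigma^{8i}ko,
\]
and the right choice is the product over $i\ge0$. This is not a connective cover, and the splitting is only additive, so it is not evidently a ring. Our main observation is that the Tate-valued Frobenius takes the $j$-invariant to a uniformizer. It therefore identifies $\LK\tmf$ with the $K(1)$-localization of the desired factor, and the factor itself is the connective cover of a pullback of $E_\infty$-rings. In Section~\ref{sec:mmf} we add Davies' Adams operation $\psi^3$ and compute the cohomology of the lift.

\subsection*{Conventions}
We work with $\infty$-categories and write $\otimes$ for the smash product. From now on, ordinary spectra and genuine $C_2$-spectra are implicitly $2$-completed, as are their sums and smash products. Motivic spectra are not completed, but $\MGL$ is localized at $2$. We write $L=\pi_*MU$ for the Lazard ring tensored with $\Z_2$.

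As in \cite{Heard}, we put $S^{p,q\sigma}=S^{p-q}\otimes S^{q\sigma}$ and $\pi^{C_2}_{p,q}X=[S^{p,q\sigma},X]^{C_2}$. The underlying homotopy groups of $X$ are $\pi^e_*X$, and its geometric fixed points are $\Phi X$. We call $X$ $n$-connective if both its underlying spectrum and $\Phi X$ are. Following \cite{HM}, $X$ is \emph{strongly even} if, for all $q$, the groups $\pi^{C_2}_{2q-1,q}X$ and $\pi^e_{2q-1}X$ vanish and $\res\colon\pi^{C_2}_{2q,q}X\to\pi^e_{2q}X$ is bijective. Strongly even spectra are closed under retracts, extensions and $\Sigma^{2,\sigma}$.

\section{Realization over \texorpdfstring{$\Z[1/2]$}{Z[1/2]}}\label{sec:real}

In this section we collect what we need about motivic spectra over $B=\Spec\Z[1/2]$, and construct the realization functor.

\subsection{The cellular motivic category}
Let $\SH(B)_{\cell}$ be the localizing subcategory generated by the spheres $S^{p,q}$. Bigraded homotopy groups detect equivalences in it. Choose polynomial generators $y_i$ of the Lazard ring, and regard them as elements of $\pi_{2i,i}\MGL$. We write $\MF$ for Spitzweck's motivic cohomology spectrum, a commutative $\MGL$-algebra which is stable under base change. The following results are in \cite{Spi1,Spi2}.

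\begin{thm}[Spitzweck]\label{thm:spitzweck}
Over $B$, the following hold.
\begin{enumerate}
\item There is an equivalence $\MGL/(2,y_1,y_2,\dots)\simeq\MF$.
\item The group $\pi_{p,q}\MGL$ vanishes if $p<2q$ or $p<q-1$.
\item The $\MF$-module $\MF\otimes\MF$ is free on the monomials of $\F_2[\xi_1,\xi_2,\dots]\otimes\Lambda(\tau_0,\tau_1,\dots)$, where $|\xi_i|=(2^{i+1}-2,2^i-1)$ and $|\tau_i|=(2^{i+1}-1,2^i-1)$.
\end{enumerate}
\end{thm}

Let $\rho,\epsilon\in\pi_{-1,-1}\MF$ be the classes of the units $-1$ and $2$, and let $\tau\in\pi_{0,-1}\MF$ be the usual generator. The mod $2$ \'etale cohomology of $B$ is $\F_2[\rho,\epsilon]/(\epsilon^2,\epsilon\rho)$ \cite{DF}, which injects into that of $\Q$. The Beilinson--Lichtenbaum theorem over Dedekind rings \cite{Gei} therefore gives
\begin{equation}\label{eq:coeff}
\MM:=\pi_{*,*}\MF\cong\F_2[\tau,\rho,\epsilon]/(\epsilon^2,\epsilon\rho).
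\end{equation}
In particular, $H^{p,q}(B;\F_2)$ is finite, and it vanishes unless $0\le p\le q$.

Let $\cA$ be the motivic Steenrod algebra, and put $\cA\mm\cA(2)=\cA/\cA(\Sq^1,\Sq^2,\Sq^4)$. Over $B$, or over a field of characteristic not $2$, this is a free module over the cohomology of the base, with one generator in the bidegree of each monomial of
\begin{equation}\label{eq:basis}
\F_2[\xi_1^4,\xi_2^2,\xi_3,\xi_4,\dots]\otimes\Lambda(\tau_3,\tau_4,\dots).
\end{equation}
See \cite{GR} for the algebras $\cA(n)$ in this generality.

The next result is used only for the boundedness and realization statements, and not for the computation of cohomology.

\begin{prop}[Morel, Schmidt--Strunk, Druzhinin]\label{prop:conn}
Over $B$ we have $\pi_{p,q}\unit=0$ for $p<q-1$.
\end{prop}
\begin{proof}
The Nisnevich sheaves $\underline{\pi}_{p,q}\unit$ vanish for $p<q-1$, by the stable connectivity theorem over a one-dimensional base \cite{SS,Dru}. By Morel's theorem over fields, $\underline{\pi}_{q-1,q}\unit$ is supported at the closed points of $B$, so it has no first cohomology. Since $B$ has Nisnevich cohomological dimension $1$, the descent spectral sequence gives the claim.
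\end{proof}

\subsection{The realization functor}
\begin{defn}
Let $\cC=\SH(C_2)\times_{\Sp}\Fun(B\Z,\Sp)$. An object of $\cC$ is a $C_2$-spectrum $X$ together with an automorphism $\psi$ of its underlying spectrum. No compatibility between $\psi$ and the $C_2$-action is required.
\end{defn}

\begin{prop}\label{prop:F}
There is a symmetric monoidal, colimit preserving functor
\[
F\colon\SH(B)_{\cell}\to\cC
\]
whose first component is $C_2$-equivariant Betti realization, and such that $\psi$ has degree $3^q$ on $F(S^{p,q})$.
\end{prop}
\begin{proof}
The first component is base change to $\R$, followed by the functor of Heller and Ormsby \cite{HO} and $2$-completion.

Bachmann's rigidity theorem \cite{Bac} identifies $2$-complete \'etale motivic spectra over $B$ with $2$-complete hypersheaves of spectra on the small \'etale site of $B$. The resulting \'etale realization is symmetric monoidal, preserves colimits, and takes $S^{2,1}$ to an invertible sheaf with homology $\Z_2(1)$ in degree $2$. Its stalk at $\Spec\CC$ is complex Betti realization. Indeed, the latter satisfies \'etale hyperdescent, so it factors through the stalk by a symmetric monoidal, colimit preserving endofunctor of $\Sp$, which must be the identity.

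Now embed the strict henselization of $B$ at $3$ into $\CC$. This gives a symmetric monoidal transformation from the stalk at $\overline{\F}_3$ to the stalk at $\CC$. Such a transformation is an equivalence on invertible objects, and hence on cellular ones. We define $\psi$ by transporting the action of Frobenius or of its inverse, whichever acts on $\Z_2(1)$ by $3$.
\end{proof}

The $C_2$-spectra underlying $F(\MGL)$ and $F(\MF)$ are $M\R$ and $H\underline{\F}_2$ \cite{Heard,HO}. Let $G$ be the right adjoint of $F$; it is lax symmetric monoidal. For $X\in\cC$ we put
\[
\pi_{p,q}X=[F(S^{p,q}),X]=\pi_{p,q}GX.
\]
The definition of $\cC$ gives a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\pi^e_{p+1}X\to\pi_{p,q}X\to\pi^{C_2}_{p,q}X\xrightarrow{(\psi-3^q)\res}\pi^e_pX\to\pi_{p-1,q}X\to\cdots.
\end{equation}
The cells of $S^{p,q\sigma}$ have dimension at most $\max(p,p-q)$. Consequently
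\begin{equation}\label{eq:vanish}
\pi_{p,q}X=0\quad\text{if $X$ is $n$-connective and }n>\max(p+1,p-q).
\end{equation}

\begin{lem}\label{lem:point}
The map $\pi_{p,q}\MF\to\pi_{p,q}F(\MF)$ is bijective for $p\ge2q$, and its source vanishes for $p<2q$.
\end{lem}
\begin{proof}
The vanishing is clear from \eqref{eq:coeff}. The part of $\pi^{C_2}_{*,*}H\underline{\F}_2$ with $p\ge2q$ is the polynomial ring on the images of $\tau$ and $\rho$ \cite{HK,HO}. In \eqref{eq:les} the map $\psi-3^q$ is zero. So in this range the only further classes of $\pi_{*,*}F(\MF)$ are one in each bidegree $(-1,q)$ with $q\le-1$.

It remains to see that these are the images of the classes $\epsilon\tau^i$. Since $2$ is a square in $\R$, the latter vanish in $\pi^{C_2}_{*,*}$. Their images under the second component of $F$ lie in $H^1(\Z;\F_2)=H^1_{\text{\'et}}(\F_3;\F_2)$, and equal the Kummer class of $2$. This is non-zero, because $2$ is not a square in $\F_3$.
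\end{proof}

\section{Lifting even spectra}\label{sec:lift}

In this section we construct a functor from $\cC$ to motivic spectra, and show that it inverts realization on objects with even bordism.

\subsection{The Chow connective cover}
Call a cellular motivic spectrum \emph{Chow connective} if it lies in the subcategory generated under colimits and extensions by the spheres $S^{2n,n}$, $n\in\Z$. Call it \emph{Chow negative} if $\pi_{p,q}$ vanishes for all $p\ge2q$. These two classes form a $t$-structure \cite[Proposition 1.4.4.11]{HA}. Thus a map $Y\to Z$ is the Chow connective cover of $Z$ exactly when $Y$ is Chow connective and the cofiber is Chow negative. Chow connective spectra are closed under smash products, so the cover is a lax symmetric monoidal functor.

\begin{defn}
For $X\in\cC$, let $\nu X$ be the Chow connective cover of $GX$.
\end{defn}

The functor $\nu$ is lax symmetric monoidal, it takes values in $2$-local spectra, and
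\begin{equation}\label{eq:nuhtpy}
\pi_{p,q}\nu X\cong\pi_{p,q}X\quad\text{for }p\ge2q.
\end{equation}
If $Y$ is Chow connective, the unit $Y\to GF(Y)$ factors canonically through $\nu F(Y)$. Theorem~\ref{thm:spitzweck}(1) and Lemma~\ref{lem:point} show that
\begin{equation}\label{eq:nuH}
\MF\simeq\nu F(\MF),
\end{equation}
given that $\MGL$ is Chow connective. This is part of the next lemma. It also implies that $\nu$ takes $F(\MGL)$-modules to $\MGL$-modules.

\begin{lem}\label{lem:projection}
The spectrum $\MGL$ is Chow connective. If $X\in\cC$ is connective, then the natural map $\MGL\otimes\nu X\to\nu(F(\MGL)\otimes X)$ is an equivalence.
\end{lem}
\begin{proof}
The localization at $2$ plays no role, so we may write $\MGL=\colim P_i$, where $P_i$ is $\Sigma^{-2i,-i}$ of the Thom spectrum of the tautological bundle on the Grassmannian of $i$-planes in $2i$-space. By the Schubert stratification and purity, $P_i$ is a finite extension of spheres $S^{2n,n}$. Hence $\MGL$ is Chow connective, and $\MGL\otimes-$ preserves both Chow connective and Chow negative spectra. It follows that $\MGL\otimes\nu X$ is the cover of $\MGL\otimes GX$.

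As $P_i$ is dualizable, we have $P_i\otimes GX\simeq G(F(P_i)\otimes X)$. The connectivity of the cofiber of $F(P_i)\to F(\MGL)$ tends to infinity, by the cell structures of complex and real Grassmannians. So \eqref{eq:vanish} gives
\[
\pi_{p,q}(\MGL\otimes GX)\cong\colim_i\pi_{p,q}(F(P_i)\otimes X)\cong\pi_{p,q}(F(\MGL)\otimes X).
\]
Thus $\MGL\otimes GX\simeq G(F(\MGL)\otimes X)$.
\end{proof}

\begin{lem}\label{lem:negative}
If an $\MGL$-module $Y$ is Chow connective, then $\pi_{p,q}Y=0$ for $p<2q$.
\end{lem}
\begin{proof}
The vanishing holds for $\Sigma^{2n,n}\MGL$ by Theorem~\ref{thm:spitzweck}(2), and it is preserved by colimits and extensions. So it holds for $\MGL\otimes Y$, of which $Y$ is a retract.
\end{proof}

\subsection{Even modules}
\begin{defn}
An object $E\in\cC$ is \emph{even} if it is connective and strongly even as a $C_2$-spectrum, and each $\pi^e_{2q}E$ is a finitely generated $\Z_2$-module on which $\psi$ acts by $3^q$.
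\end{defn}

For even $E$, the sequence \eqref{eq:les} gives natural isomorphisms
\begin{equation}\label{eq:even}
\pi_{2q,q}E\cong\pi^e_{2q}E\cong\pi_{2q-1,q}E.
\end{equation}

\begin{exmp}\label{exmp:free}
Call an $\MGL$-module $V$ \emph{free} if it has the form $\bigvee_i\Sigma^{2n_i,n_i}\MGL$, with all $n_i\ge0$ and each value taken finitely often. Then $F(V)$ is even. Indeed, $M\R$ is strongly even by Hu and Kriz \cite{HK}, and $\pi^e_{2q}F(\MGL)$ is spanned by the realizations of maps $S^{2q,q}\to\MGL$.
\end{exmp}

The functor $\nu$ is not exact. The following lemma provides the exactness that we need.

\begin{lem}\label{lem:exact}
Let $E'\to E\to E''$ be a cofiber sequence of $F(\MGL)$-modules.
\begin{enumerate}
\item If $E$ and $E''$ are even and $\pi^e_*E\to\pi^e_*E''$ is surjective, then $E'$ is even.
\item If $E'$ and $E$ are even and $\pi^e_*E'\to\pi^e_*E$ is injective, then $\nu E'\to\nu E\to\nu E''$ is a cofiber sequence.
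\end{enumerate}
\end{lem}
\begin{proof}
For (1), the conditions on $\pi^e_*E'$ are clear. The map $E\to E''$ is surjective on $\pi^{C_2}_{2q,q}$, so $E'$ is connective and $\pi^{C_2}_{2q-1,q}E'=0$. Since $\pi^e_{2q+1}E''=0$, every class in $\pi^{C_2}_{2q+1,q}E''$ is the product of the Euler class $a_\sigma$ with a class in $\pi^{C_2}_{2q+2,q+1}E''$. Hence $E\to E''$ is also surjective on $\pi^{C_2}_{2q+1,q}$. The groups $\pi^{C_2}_{2q,q}$ therefore form a short exact sequence, and restriction is bijective for $E'$.

For (2), let $C'$ and $C$ be the cofibers of $\nu E'\to GE'$ and $\nu E\to GE$. We must show that the cofiber of $C'\to C$ is Chow negative. Both $C'$ and $C$ are Chow negative, so this amounts to the injectivity of $\pi_{2q-1,q}C'\to\pi_{2q-1,q}C$. By Lemma~\ref{lem:negative} and \eqref{eq:even}, this map is $\pi^e_{2q}E'\to\pi^e_{2q}E$.
\end{proof}

\begin{lem}\label{lem:free}
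If $V$ is a free $\MGL$-module, then $V\to\nu F(V)$ is an equivalence mod $2$.
\end{lem}
\begin{proof}
Lemma~\ref{lem:exact}(2), applied to multiplication by $2$, gives $(\nu F(V))/2\simeq\nu F(V/2)$. Write $C(Y)$ for the cofiber of $Y\to GF(Y)$; this is an exact functor of $Y$. We have to show that $C(V/2)$ is Chow negative.

Fix $p\ge2q$, and let $n$ be large. Let $V''$ be obtained from $V$ by discarding the summands with $n_i\ge n$ and then coning off $y_1^n,\dots,y_n^n,y_{n+1},y_{n+2},\dots$. By Theorem~\ref{thm:spitzweck}(1), $V''/2$ is a finite extension of spectra $\Sigma^{2m,m}\MF$. So $C(V''/2)$ is Chow negative by Lemma~\ref{lem:point}.

The fiber $V'$ of $V\to V''$ is generated under colimits and extensions by the spectra $\Sigma^{2m,m}\MGL$ with $m\ge n$. For large $n$, Theorem~\ref{thm:spitzweck}(2) gives $\pi_{p-1,q}(V'/2)=0$. Also $F(V'/2)$ is $n$-connective, so $\pi_{p,q}F(V'/2)=0$ by \eqref{eq:vanish}. Thus $\pi_{p,q}C(V'/2)=0$, and so $\pi_{p,q}C(V/2)=0$.
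\end{proof}

\subsection{The comparison theorem}
For a spectrum $X$, or for the underlying spectrum of an object of $\cC$, put
\[
T_{s,n}(X)=\Tor^L_s(\F_2,MU_*X)_{2n}.
\]
We give this group the motivic bidegree $(2n+s,n)$.

\begin{thm}\label{thm:lift}
Let $X\in\cC$ be connective, and suppose that $F(\MGL)\otimes X$ is even.
\begin{enumerate}
\item The $\MF$-module $\MF\otimes\nu X$ is the colimit of a sequence $0=W_{-1}\to W_0\to W_1\to\cdots$ with
\[
W_s/W_{s-1}\simeq\bigvee_{n\ge0}\Sigma^{2n+s,n}\MF\otimes_{\F_2}T_{s,n}(X).
\]
A map $X\to X'$ of such objects lifts to a map of these sequences, which on the quotients is induced by $T_{s,n}(X)\to T_{s,n}(X')$.
\item The spectrum $\nu X$ is generated under colimits and extensions by spheres $S^{p,q}$ with $p\ge q-1$.
\item The counit $F(\nu X)\to X$ is an equivalence.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Put $E_0=F(\MGL)\otimes X$. Given an even module $E_s$, choose minimal generators of the $L$-module $\pi^e_*E_s$. By \eqref{eq:even} they define a module map $F(V_s)\to E_s$ with $V_s$ free. Its fiber $E_{s+1}$ is even by Lemma~\ref{lem:exact}(1). The modules $\pi^e_*F(V_s)$ form a minimal free resolution of $MU_*X$, so the generators of $V_s$ form a basis of $T_{s,*}(X)$.

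Lemma~\ref{lem:exact}(2) gives cofiber sequences of $\MGL$-modules
\[
\nu F(V_s)\to\nu E_s\to\Sigma\nu E_{s+1}.
\]
By Lemma~\ref{lem:negative}, the homotopy of $\Sigma^s\nu E_s$ vanishes for $p<2q+s$. Hence $\colim_s\Sigma^s\nu E_s=0$. The fibers of the maps $\nu E_0\to\Sigma^{s+1}\nu E_{s+1}$ therefore form an exhaustive filtration of $\nu E_0$, with quotients $\Sigma^s\nu F(V_s)$. Now apply $\MF\otimes_{\MGL}-$. By Lemma~\ref{lem:projection} we obtain a filtration of $\MF\otimes\nu X$. By Lemma~\ref{lem:free} its quotients are $\Sigma^s\MF\otimes_{\MGL}V_s$, as claimed.

Given $X\to X'$, we use \eqref{eq:even} to choose, inductively, maps $F(V_s)\to F(V'_s)$ over $E_s\to E'_s$. These give a map of filtrations. By \eqref{eq:nuhtpy} and \eqref{eq:even}, the maps on $\pi_{2*,*}\nu F(V_s)$ form a map of free resolutions covering $MU_*X\to MU_*X'$. On the generators of $W_s/W_{s-1}$ we therefore get the induced map on $\Tor$.

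(2) Let $Y\to GX$ be the cover with respect to the spheres $S^{p,q}$ with $p\ge2q$ and $p\ge q-1$, and let $C$ be its cofiber. Then $\pi_{p,q}C=0$ in these bidegrees. Suppose instead that $2q\le p\le q-2$. Then $p\le-4$, so $\pi_{p,q}GX=0$ by \eqref{eq:vanish}. Also $\pi_{p-1,q}Y=0$ by Proposition~\ref{prop:conn}. So $C$ is Chow negative, and $Y\simeq\nu X$.

(3) The counit is an equivalence for each $F(V_s)$, by Lemma~\ref{lem:free}. We have $\colim_s\Sigma^s\nu E_s=0$, and $\colim_s\Sigma^sE_s=0$ because each $E_s$ is connective. So the counit is an equivalence for $E_0$. In other words, $F(\nu X)\to X$ becomes an equivalence after smashing with $M\R$. Since $M\R$ has underlying spectrum $MU$ and geometric fixed points $MO$, it now suffices to show that the $C_2$-spectrum $F(\nu X)/2$ is bounded below.

For the geometric fixed points this follows from (2). For the underlying spectrum, let $Z$ be the base change of $(\nu X)/(2,\eta)$ to $\CC$. By (2) it is bounded below in the homotopy $t$-structure. For such spectra the $\MF$-nilpotent completion is the $(2,\eta)$-completion \cite{Man,BO}, so $Z$ is the limit of its Adams tower. By (1), and because $\pi_{*,*}\MF=\F_2[\tau]$ over $\CC$, the layers of this tower have $\pi_{p,q}=0$ for $p<0$. Thus $\pi_{p,q}Z=0$ for $p<-1$. The homotopy of the Betti realization of the cellular torsion spectrum $Z$ is obtained from $\pi_{*,*}Z$ by inverting $\tau$ \cite{BS}, so this realization is bounded below. As $\eta$ is nilpotent in $\Sp$, the underlying spectrum of $F(\nu X)/2$ is bounded below too.
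\end{proof}

\section{Equivariant modular forms}\label{sec:equiv}

In this section we prove the following theorem. The group $C_2$ acts trivially on $\tmf$ throughout.

\begin{thm}\label{thm:equiv}
There is a connective commutative algebra $\tmf_{C_2}$ in $\SH(C_2)$ with underlying $E_\infty$-ring $\tmf$, such that $\Phi(\tmf_{C_2})\simeq\bigvee_{i\ge0}\Sigma^{8i}ko$ and $M\R\otimes\tmf_{C_2}$ is strongly even.
\end{thm}

\subsection{Recollections on topological modular forms}
We use the following known facts. In (T1), $E(2)$ is the exterior algebra on the Milnor primitives $Q_0,Q_1,Q_2$.
\begin{enumerate}
\item[(T1)] We have $H^*\tmf\cong A\mm A(2)$ and $H^*\tmf_1(3)\cong A\mm E(2)$ \cite{Mat,LN}.
\item[(T2)] The $E_\infty$-$\tmf$-algebra $\tmf_1(3)$ is complex orientable, with homotopy $\Z_2[a_1,a_3]$, where $|a_i|=2i$. Here $v_1\equiv a_1$ modulo $2$, and $v_2\equiv a_3$ modulo $(2,a_1)$. The modular forms $c_4$ and $\Delta$ are congruent modulo $2$ to $a_1^4$ and $a_3^3(a_1^3+a_3)$ \cite{LN}.
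\item[(T3)] The group $C_2=(\Z/3)^\times$ acts on $\tmf_1(3)$ by $\tmf$-algebra maps. The equivariant connective cover $\overline{\tmf_1(3)}$ of the associated cofree $C_2$-spectrum is strongly even and admits a unital map from $M\R$ \cite{HM}.
\item[(T4)] We have $\pi_*\LK\tmf\cong(\pi_*KO)[j^{-1}]^\wedge_2$, where $j^{-1}=\Delta/c_4^3$ \cite{Lau,DFHH}.
\item[(T5)] String bundles are $\tmf$-orientable \cite{DFHH}.
\end{enumerate}

\begin{thm}[Bailey--Ricka \cite{BR}]\label{thm:BR}
There is an equivalence of spectra $\tmf^{tC_2}\simeq\prod_{i\in\Z}\Sigma^{8i}ko$.
\end{thm}

Put $R=\tmf^{tC_2}$. We fix such an equivalence and write $R\simeq R_-\vee R_+$, where $R_-$ is the product of the factors with $i<0$, and $R_+\simeq\bigvee_{i\ge0}\Sigma^{8i}ko$ is the product of the others. Recall that for any spectrum $X$, the spectrum $(\LK X)/2$ is obtained from $X/2$ by inverting the Adams self-map $v_1^4$ of the mod $2$ Moore spectrum.

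\begin{lem}\label{lem:dvr}
There are a class $\beta\in\pi_8R$ reducing to $v_1^4\in\pi_8(R/2)$ and a unit $e\in\pi_{-8}R$. For $z=\beta e$ there are ring isomorphisms
\[
(\pi_0R)/2\cong\F_2[[z]],\qquad(\pi_0\LK R)/2\cong\F_2((z)).
\]
The summand $(\pi_0\LK R_-)/2$ corresponds to $z\F_2[[z]]$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:BR} we have $\pi_{8n-1}R=0$, and so
\[
\pi_{8n}(R/2)=(\pi_{8n}R)/2\cong\prod_{i\le n}\F_2.
\]
In particular $\beta$ exists. The Adams map is $R$-linear, so it acts on these groups as multiplication by $\beta$. In terms of the product decomposition, it is the inclusion $\prod_{i\le n}\F_2\subset\prod_{i\le n+1}\F_2$.

The bundle $8\sigma$ on $BC_2$ is string: its classes $w_1,w_2,w_4$ vanish, and $H^4(BC_2;\Z)$ injects into mod $2$ cohomology. Its Euler class, which exists by (T5), gives the unit $e$. So $z$ acts injectively on $(\pi_0R)/2$, and $z^n$ generates the ideal $\prod_{i\le-n}\F_2$. This gives the first isomorphism.

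Next, $\pi_{-1}((\LK R)/2)=0$, so $\pi_{-1}\LK R=0$ by completeness. Hence $(\pi_0\LK R)/2$ equals $\pi_0((\LK R)/2)$, which is obtained by inverting $z$. Finally, the Adams map is bijective on $\pi_n(R_-/2)$ for $n\ge-8$. So $(\pi_0\LK R_-)/2$ is $\prod_{i<0}\F_2=z\F_2[[z]]$.
\end{proof}

\subsection{The Tate-valued Frobenius}
Every $E_\infty$-ring $E$ has a natural $E_\infty$-map $\varphi\colon E\to E^{tC_2}$, the composite of the Tate diagonal with the multiplication \cite[Section IV.1]{NS}. Here $C_2$ acts trivially on $E$. Suppose that $E$ is complex oriented, and let $x\in\pi_{-2}E^{hC_2}$ be the Euler class of $2\sigma$. For $y\in\pi_{2n}E$, it follows from the definition that
\begin{equation}\label{eq:frob}
\varphi(y)=x^nP(y),
\end{equation}
where the total square $P(y)\in\pi_{4n}E^{hC_2}$ restricts to $y^2\in\pi_{4n}E$.

\begin{prop}\label{prop:pole}
The image of $\varphi(j^{-1})$ in $(\pi_0\LK R)/2=\F_2((z))$ has a pole of order exactly $1$.
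\end{prop}
\begin{proof}
We compare with $R_1=\tmf_1(3)^{tC_2}$, formed for the \emph{trivial} action. Its homotopy is the graded ring $\Z_2[a_1,a_3]((x))/[2](x)$. Put $s=a_1x$ and $w=a_3x^3$, both of degree $0$. By (T2), the reduction of $[2](x)/x$ modulo $2$ is a power series in $s$ and $w$ with linear part $s+w$. It follows that
\[
\pi_*(R_1/2)\cong\F_2[[w]][x^{\pm1}],\qquad(\pi_*\LK R_1)/2\cong\F_2((w))[x^{\pm1}].
\]
Let $\val$ be the $w$-adic valuation, so that $\val(x)=0$ and $\val(a_1)=\val(a_3)=1$. The ring map $R\to R_1$ takes $\F_2[[z]]$ into $\F_2[[w]]$, and takes $z$ to a unit multiple of $a_1^4$. It therefore multiplies valuations by $4$. By naturality of $\varphi$, we must show that $\val\varphi(\Delta/c_4^3)=-4$.

The class $a_1\in\pi_2(\tmf_1(3)/2)$ comes from the mod $2$ Moore spectrum, and $\varphi$ is unital. So $\varphi(a_1)\equiv a_1$ modulo $2$, and $\val\varphi(a_1)=1$.

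By \eqref{eq:frob}, $x^{-3}\varphi(a_3)$ is $a_3^2$ plus a series in monomials $a_1^ia_3^lx^m$ with $m\ge1$ and $i+3l=6+m$. Each of these has valuation $i+l\ge3$. So $\val\varphi(a_3)=2$.

By (T2) we conclude that $\val\varphi(\Delta)=3\cdot2+\min(3,2)=8$, while $\val\varphi(c_4^3)=12$.
\end{proof}

\begin{cor}\label{cor:half}
The composite $\LK\tmf\xrightarrow{\varphi}\LK R\to\LK R_+$ is an equivalence.
\end{cor}
\begin{proof}
On $\pi_0$ modulo $2$ it is the map $\F_2[j^{-1}]\to\F_2((z))/z\F_2[[z]]$, which is bijective by Proposition~\ref{prop:pole}. Let $Y=S/2\otimes S/\eta$. Both spectra have the homotopy groups of a completed sum of copies of $KO$. So for either of them, say $Z$, we have $\pi_0(Y\otimes Z)=(\pi_0Z)/2$ and $\pi_{-1}(Y\otimes Z)=0$. The complex $Y$ has a self-map of degree $2$ which is a $K(1)$-equivalence \cite{DM}. Hence our map becomes an equivalence after smashing with $Y$. Since $Y$ has type $1$ and both spectra are $K(1)$-local, it is an equivalence.
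\end{proof}

\begin{rem}
The Frobenius cannot be replaced by the canonical map $\tmf\to R$. The same calculation shows that the latter takes $j^{-1}$ to an element with a pole of order $2$.
\end{rem}

Define an $E_\infty$-ring $\Pi$ by the pullback square
\[
\begin{tikzcd}
\Pi\arrow{r}\arrow{d}&\LK\tmf\arrow{d}{\varphi}\\
R\arrow{r}&\LK R.
\end{tikzcd}
\]
Note that $\Pi$ does not depend on the splitting of $R$.

\begin{lem}\label{lem:gap}
The composite $\Pi\to R\to R_+$ is an isomorphism on $\pi_n$ for $n\ge-7$. In particular, $\tau_{\ge0}\Pi\simeq R_+$, and $\tau_{<0}\Pi$ is concentrated in degrees at most $-8$.
\end{lem}
\begin{proof}
By Corollary~\ref{cor:half}, $\LK R_-$ maps by an equivalence to the cofiber of the right vertical map. So the fiber of $\Pi\to R_+$ is the fiber $Z$ of $R_-\to\LK R_-$. The Adams map is bijective on $\pi_n(R_-/2)$ for $n\ge-8$, so $\pi_n(Z/2)=0$ in this range. As $Z$ is $2$-complete, $\pi_nZ=0$ for $n\ge-8$.
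\end{proof}

A commutative algebra in $\SH(C_2)$ is specified, through the Tate square, by an $E_\infty$-ring $E$ with $C_2$-action and an $E_\infty$-map from the intended geometric fixed points to $E^{tC_2}$.

\begin{defn}
Let $\tmf_{C_2}$ be the commutative algebra specified by $\tmf$ with the trivial action and the map $\tau_{\ge0}\Pi\to\tmf^{tC_2}$.
\end{defn}

\subsection{Evenness}
We compare $\tmf_{C_2}$ with $\overline{\tmf_1(3)}$ by means of an equivariant version of the eight-cell complex in \cite{Mat}. We obtain it from J.~H.~Smith's idempotent construction, which is used in a similar way in \cite{BGL}.

\begin{lem}\label{lem:D}
There is a retract $D$ of a finite $C_2$-spectrum such that:
\begin{enumerate}
\item $H^*\Phi D\cong A(1)$ as $A(1)$-modules, and $H^*D\cong A(2)\mm E(2)$ as $A(2)$-modules;
\item $M\R\otimes D\simeq\bigvee_n\Sigma^{2n,n\sigma}M\R$ as $M\R$-modules, where $n$ runs over $0,1,2,3,3,4,5,6$.
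\end{enumerate}
\end{lem}
\begin{proof}
The motivic Hopf maps in $\pi_{1,1}\unit$ and $\pi_{3,2}\unit$ have product zero \cite{DI}. Realizing them, we can form a $C_2$-spectrum $Q$ with cells $S^0$, $S^{2,\sigma}$ and $S^{6,3\sigma}$, each attached to the preceding one by a Hopf map. These attaching maps are the first two classical Hopf maps on underlying spectra, and $\pm2$ and $\eta$ on geometric fixed points. So $H^*\Phi Q$ has a basis $x_0,x_1,x_3$ with $\Sq^1x_0=x_1$ and $\Sq^2x_1=x_3$, and $H^*Q$ is the double of this module.

Choose a primitive idempotent of $\Z_{(2)}[\Sigma_3]$ belonging to the two-dimensional simple module, and let $\Sigma^{2,\sigma}D$ be its image on $Q^{\otimes3}$. The corresponding summand of $(H^*\Phi Q)^{\otimes3}$ has a basis in degrees $1,2,3,4,4,5,6,7$. Up to a permutation of the factors, its bottom class is
\[
x_1\otimes x_0\otimes x_0+x_0\otimes x_1\otimes x_0.
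\]
By the Cartan formula, the Milnor operation $\Sq(3,1)$ takes this class to
\[
x_3\otimes x_1\otimes x_3+x_1\otimes x_3\otimes x_3\ne0.
\]
As $\Sq(3,1)$ spans the socle of the eight-dimensional algebra $A(1)$, the summand is free of rank one. Its double is $A(2)\mm E(2)$, which proves (1).

Since $M\R$ is strongly even, $M\R\otimes Q$ is a sum of modules $\Sigma^{2n,n\sigma}M\R$. So $M\R\otimes D$ is a retract of a finite sum of such modules. Finitely generated graded projective modules over $\pi^{C_2}_{2*,*}M\R=L$ are free, and the degrees can be read off from (1).
\end{proof}

\begin{prop}\label{prop:wood}
There is an equivalence of $C_2$-spectra $\tmf_{C_2}\otimes D\simeq\overline{\tmf_1(3)}$.
\end{prop}
\begin{proof}
Projection to the bottom summand in Lemma~\ref{lem:D}(2), together with (T3), gives a map
\[
D\to M\R\otimes D\to M\R\to\overline{\tmf_1(3)},
\]
which is an isomorphism on $H^0$ of underlying spectra. It extends to a $\tmf$-linear map $\tmf\otimes D\to\tmf_1(3)$ of spectra with $C_2$-action. By (T1) and Lemma~\ref{lem:D}(1), the cohomology of each side is the cyclic module $A\mm E(2)$, so this map is an equivalence.

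The $C_2$-spectrum $\tmf_{C_2}\otimes D$ is connective. It remains to show that it is the connective cover of its cofree completion. By the Tate square, this holds if the cofiber of
\[
\tau_{\ge0}\Pi\otimes\Phi D\to R\otimes\Phi D\simeq(\tmf\otimes D)^{tC_2}
\]
is concentrated in negative degrees.

The cohomology of $\Phi D$ is free over $A(1)$, so $\Phi D$ is a $K(1)$-acyclic finite spectrum with cells in dimensions $0$ to $6$. The fiber of $\Pi\to R$ is $K(1)$-local, so $\Pi\otimes\Phi D\simeq R\otimes\Phi D$. The cofiber in question is therefore $\tau_{<0}\Pi\otimes\Phi D$. By Lemma~\ref{lem:gap} it is concentrated in degrees at most $-8+6<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Lemma~\ref{lem:gap} identifies the geometric fixed points. By Lemma~\ref{lem:D}(2) and Proposition~\ref{prop:wood}, $M\R\otimes\tmf_{C_2}$ is a retract of $M\R\otimes\overline{\tmf_1(3)}$. The latter is strongly even by (T3), because $M\R$ is built from cells $S^{2n,n\sigma}$ with $n\ge0$, finitely many for each $n$.
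\end{proof}

\section{Motivic modular forms}\label{sec:mmf}

We now lift $\tmf_{C_2}$ to $\Z[1/2]$ and prove Theorem~\ref{thm:main}.

\subsection{The definition}
The remaining input is an Adams operation.

\begin{thm}[Davies \cite{Dav}]
There is an $E_\infty$-endomorphism $\psi^3$ of the $2$-complete spectrum $\tmf$ which acts on $\pi_{2q}\tmf\otimes\Q$ as multiplication by $3^q$.
\end{thm}

Since $H^*\tmf$ is a cyclic $A$-module, $\psi^3$ is an equivalence. So $X=(\tmf_{C_2},\psi^3)$ is a connective commutative algebra in $\cC$.

\begin{defn}
The spectrum of \emph{motivic modular forms} is the cellular $E_\infty$-ring $\mmf=\nu X$.
\end{defn}

\begin{lem}\label{lem:Xeven}
The objects $F(\MGL)\otimes X$ and $F(\MGL)\otimes F(\MF)$ are even.
\end{lem}
\begin{proof}
The second is a sum of objects $F(\Sigma^{2n,n}\MF)$ with $n\ge0$, finitely many for each $n$. The first is strongly even by Theorem~\ref{thm:equiv}. Its underlying homotopy $MU_*\tmf$ is a summand of $MU_*\tmf_1(3)$, so it is torsion-free and of finite type. We may therefore compute $\psi$ rationally, where $MU_*\tmf$ is spanned by products of classes from $\pi_*MU$ and $\pi_*\tmf$. On both factors, $\psi$ acts by $3^q$ in degree $2q$.
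\end{proof}

The reduction $\pi_0\tmf\to\F_2$ induces a map of Mackey functors $\underline{\pi}_0\tmf_{C_2}\to\underline{\F}_2$, and so a map $\tmf_{C_2}\to H\underline{\F}_2$. Its underlying map is unchanged by precomposition with $\psi^3$, so it lifts to a map $X\to F(\MF)$ in $\cC$. Applying $\nu$ and using \eqref{eq:nuH}, we obtain
\[
\iota\colon\mmf\to\MF.
\]

\subsection{The cohomology of \texorpdfstring{$\mmf$}{mmf}}
\begin{lem}\label{lem:tor}
The bigraded vector space $T_{*,*}(H\F_2)$ has a basis in the bidegrees of the monomials of Theorem~\ref{thm:spitzweck}(3), and $T_{*,*}(\tmf)$ has a basis in the bidegrees of the monomials of \eqref{eq:basis}. The map $T_{*,*}(\tmf)\to T_{*,*}(H\F_2)$ is injective.
\end{lem}
\begin{proof}
For a complex oriented ring spectrum $E$, flatness of $MU_*MU$ gives
\[
\Tor^L(\F_2,MU_*E)\cong\Tor^L(H_*(MU;\F_2),\pi_*E).
\]
The module $H_*(MU;\F_2)$ is free over $L/(2,v_1,v_2,\dots)$, on a basis in the degrees of the monomials in the $\xi_i$. So $T_{*,*}(E)$ is the tensor product of $\F_2[\xi_1,\xi_2,\dots]$ with the homology of the Koszul complex
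\[
\pi_*E\otimes\Lambda(\tau_0,\tau_1,\dots),\qquad d\tau_0=2,\quad d\tau_i=v_i.
\]
This is natural for maps of oriented rings. For $E=H\F_2$ the differential is zero, which gives the first claim.

For $E=\tmf_1(3)$, the sequence $2,v_1,v_2$ is regular with quotient $\F_2$. So the projection of the Koszul complex to $\Lambda(\tau_3,\tau_4,\dots)$ is a quasi-isomorphism. It factors through the Koszul complex of $H\F_2$. Hence $T_{*,*}(\tmf_1(3))$ is isomorphic to $\F_2[\xi_1,\xi_2,\dots]\otimes\Lambda(\tau_3,\tau_4,\dots)$, and injects into $T_{*,*}(H\F_2)$.

Finally, $\tmf_1(3)\simeq\tmf\otimes D$ as $\tmf$-modules, and $MU_*D$ is a free $L$-module. So
\[
T_{*,*}(\tmf_1(3))\cong T_{*,*}(\tmf)\otimes H_*D,
\]
and $T_{*,*}(\tmf)$ is the summand belonging to the bottom cell. This proves injectivity. The Poincar\'e series of $H_*D$ is that of $\F_2[\xi_1,\xi_2]/(\xi_1^4,\xi_2^2)$, and dividing by it gives the series of \eqref{eq:basis}.
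\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove (1) over $B$. By Lemma~\ref{lem:Xeven}, Theorem~\ref{thm:lift}(1) applies to the map $X\to F(\MF)$. It gives a map of convergent spectral sequences
\[
\begin{tikzcd}
\MM\otimes T_{*,*}(\tmf)\arrow[Rightarrow]{r}\arrow{d}&\pi_{*,*}(\MF\otimes\mmf)\arrow{d}{\iota_*}\\
\MM\otimes T_{*,*}(H\F_2)\arrow[Rightarrow]{r}&\pi_{*,*}(\MF\otimes\MF).
\end{tikzcd}
\]
The ring $\MM$ is finite in each bidegree and is concentrated in $p-q\ge0$. Only finitely many monomials in the $\xi_i$ and $\tau_i$ have $p-q$ below a given bound. So the $E^1$-terms are finite in each bidegree. By Theorem~\ref{thm:spitzweck}(3) and Lemma~\ref{lem:tor}, the lower $E^1$-term has the same dimension as its abutment in each bidegree. The lower spectral sequence therefore collapses. The left vertical map is injective, so the upper one collapses as well.

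It follows that $\pi_{*,*}(\MF\otimes\mmf)$ is a free $\MM$-module on generators in the bidegrees of \eqref{eq:basis}, and that $\iota_*$ is injective with free cokernel. All the modules involved are cellular. So $\MF\otimes\mmf$ is a sum of suspensions of $\MF$, and it splits off $\MF\otimes\MF$ as an $\MF$-module. Dually, the map
\[
\cA\to H^{*,*}(\mmf;\F_2),\qquad\theta\mapsto\theta(\iota),
\]
is surjective.

The classes $\Sq^1\iota$, $\Sq^2\iota$ and $\Sq^4\iota$ have bidegrees $(1,0)$, $(2,1)$ and $(4,2)$. The cohomology of $B$ vanishes in these bidegrees and in negative weights, and every monomial of \eqref{eq:basis} other than $1$ has weight at least $4$. So these three classes are zero. We obtain a surjection $\cA\mm\cA(2)\to H^{*,*}(\mmf;\F_2)$ between free modules of finite type with generators in the same bidegrees. It is therefore an isomorphism.

The decomposition of $\MF\otimes\mmf$, the splitting, and the vanishing of the three classes are preserved by base change. So the last step applies equally over any field of characteristic not $2$. This proves (1).

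By Theorem~\ref{thm:lift}(3), the counit $F(\mmf)\to X$ is an equivalence of commutative algebras. The complex and real Betti realizations are the underlying spectrum and the geometric fixed points of the equivariant realization, so (2) follows from Theorem~\ref{thm:equiv}. Finally, Lemma~\ref{lem:projection}, \eqref{eq:nuhtpy} and \eqref{eq:even} give (3).
\end{proof}

\subsection{Some consequences}
\begin{proof}[Proof of Corollary~\ref{cor:adams}]
The $E_2$-term is given by Theorem~\ref{thm:main}(1) and change of rings. By Theorem~\ref{thm:lift}(2), $\mmf_k$ is bounded below in the homotopy $t$-structure. Its $\MF$-nilpotent completion is therefore its $(2,\eta)$-completion \cite{Man,BO}.
\end{proof}

The construction also determines half of the homotopy groups of $\mmf$ in topological terms.

\begin{cor}
Over $\Z[1/2]$, for $p\ge2q$ there is an exact sequence
\[
\pi^{C_2}_{p+1,q}\tmf_{C_2}\xrightarrow{\partial}\pi_{p+1}\tmf\to\pi_{p,q}\mmf\to\pi^{C_2}_{p,q}\tmf_{C_2}\xrightarrow{\partial}\pi_p\tmf,
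\]
where $\partial=(\psi^3-3^q)\res$.
\end{cor}
\begin{proof}
Combine \eqref{eq:les} and \eqref{eq:nuhtpy}.
\end{proof}

\begin{rem}
The spectrum $\mmf$ is a $2$-adic object, like the one in \cite{GIKR}, and the construction says nothing in characteristic $2$. We have not shown that $\mmf$ is characterized by Theorem~\ref{thm:main}, nor that it admits motivic norms.
\end{rem}

\end{document}
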